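\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}


\begin{document}

\title{Determination of a non-compact surface\\ from its Green function at one energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth complete Riemannian surface is determined up to isometry by a Green function of $-\Delta_g-\lambda$, known on an arbitrarily small open set for one value $\lambda\neq0$. Nothing is assumed about the topology of the surface, its geometry at infinity, or the behavior of the Green function there. The result follows from a local uniqueness theorem for two operators with different conformal structures, which is proved by solving a $\overline\partial$-system in two complex variables. Unknown complex potentials, incomplete surfaces and boundary data are treated as well.
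\end{abstract}

\textbf{Key words:} Calder\'on problem, fixed energy, non-compact surface, Green function, $\overline\partial$-estimates.

\section{Introduction}

We study the equation
\begin{equation}\label{eq}
Pu:=(-\Delta_g+V)u=0,\qquad x\in M,
\end{equation}
on a connected Riemannian surface $(M,g)$. The question is whether $M$, $g$ and $V$ are determined by the waves that are generated and observed in a small open set $\mathcal O\subset M$. The metric and the complex-valued potential are of class $C^\infty$. Unless stated otherwise, $M$ has no boundary. It may be non-compact, non-orientable and of infinite genus. The principal example is $V=-\lambda$, where $\lambda\neq0$ is a fixed energy.

The data are the values on $\mathcal O\times\mathcal O$ of a {\it Green function} of $P$. By this we mean any distribution $G$ on $M\times M$ such that
\begin{equation}\label{green}
P_xG=P_yG=\delta,
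\end{equation}
where $\delta$ is the kernel of the identity with respect to the area of $g$. No condition at infinity is imposed. Thus $G$ may be the kernel of a resolvent, or its limit on the continuous spectrum, or it may correspond to an unknown boundary condition on an unknown boundary. Locally, $G$ differs from the Dirichlet Green function of a small disk by a smooth function, since $P_x+P_y$ is elliptic.

The function $G$ remains a Green function if $(g,V)$ is replaced by $(cg,V/c)$ with a smooth $c>0$. We therefore call a diffeomorphism $\Phi$ an {\it equivalence} if it is conformal and
\begin{equation}\label{equiv}
\Phi^*(V_2g_2)=V_1g_1.
\end{equation}
When $V_1=V_2=-\lambda\neq0$, an equivalence is an isometry.

The usual approach to two-dimensional problems of this kind relies on exponentially growing solutions with a holomorphic phase \cite{nachman}, \cite{bukh}. It gives uniqueness from local boundary data in a bounded planar domain \cite{iuy1}, \cite{iuy2} and on a known compact surface \cite{gt}. It also applies to rapidly decaying potentials on known surfaces with Euclidean ends \cite{gst}. See \cite{harrach} for local data and bounded measurable conductivities in bounded planar domains. Exponentially growing solutions are constructed on the whole surface, and this requires compactness or precise information about infinity.

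Unknown surfaces were first considered for $V=0$. Lassas and Uhlmann \cite{lu} found the conformal class of a compact surface from local boundary data. Lassas, Taylor and Uhlmann \cite{ltu} passed to complete manifolds. They proved uniqueness for real-analytic manifolds of dimension $n\geq3$, and showed that complete surfaces with the same data need not be conformally equivalent. The analyticity of the Green function, on which these papers rest, is lost when $g$ is only smooth and $\lambda\neq0$. Smooth complete manifolds are determined by local data for the wave equation \cite{hlos}, that is, by data at all energies. At one energy, the result closest to ours is due to C\^arstea, Liimatainen and Tzou \cite{clt}: a compact surface and a potential are determined up to equivalence by measurements on the whole boundary.

The smooth anisotropic Calder\'on problem on compact manifolds of dimension $n\geq3$ was recently solved in \cite{oa1}, \cite{oa2} by a local continuation argument. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{cfku} simplified the argument and included potentials. Their local theorem \cite[Th.~2.1]{cfku} compares two different metrics when $n\geq3$. For $n=2$ it requires the metrics to be equal.

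Our main result is uniqueness at one energy for arbitrary smooth complete surfaces. It is obtained from a statement about all surfaces: a map that identifies two Green functions on a small set continues to an equivalence whose graph is closed. If the surfaces are not complete and the Green functions are the minimal positive ones, the remaining non-uniqueness consists exactly in deleting closed polar sets. The key step is a local theorem for two different conformal structures.

Let us describe this step. Near a point where the two operators might begin to differ, we write them as $L_j=-\dv\gamma_j\nabla$. Suppose that $\gamma_1-\gamma_2$ is bounded by an exponential weight $E$ with a large parameter $\tau$. We improve the bound according to the diagram
\begin{equation}\label{dia}
|\gamma_1-\gamma_2|\leq E\ \to\ H\ \to\ F\ \to\ |\gamma_1-\gamma_2|\leq\tau^CE^{9/8}.
\end{equation}
Here $F(x,y)$ is the mixed differential of a function annihilated by $L_1$ in $x$ and by $L_2$ in $y$. Its components satisfy coupled $\overline\partial$-equations for two different complex structures on $\mathbb R^4$ and their conjugates. The set $H$ is a horn-shaped neighborhood of the diagonal, whose thin part has radius about $\tau^{-1}E^{1/4}$. The assumed bound makes $H$ pseudoconvex for both structures. H\"ormander's estimate then corrects an explicit approximate solution to an exact solution $F$, and the correction is small on the diagonal because $H$ is thin. Iteration of (\ref{dia}) gives $\gamma_1=\gamma_2$ near the point.

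Several ideas come from earlier work. Points of the two surfaces are matched through the Green functions as in \cite{lu}, \cite{ltu}. From \cite{oa1}, \cite{oa2}, \cite{cfku} come the use of joint solutions and of shrinking neighborhoods of the diagonal, the choice of real parts of quotients of solutions as coordinates, the subtraction of a Taylor polynomial made of solutions, and the use of the conformal Killing equation. Those papers continue a mixed Green kernel towards the diagonal. We solve the dual approximation problem instead, by $\overline\partial$-estimates in thin tubes in the spirit of \cite{hw}. The first order form of the conductivity equation is close to the one in \cite{bu}.

Apart from standard facts of elliptic theory and potential theory, the proofs use only H\"ormander's existence theorem, which is stated in the Appendix, part II. The more technical estimates are also placed in the Appendix.

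\section{Main results}

We begin with a simple property of Green functions.

\begin{lemma}\label{jets}
Let $\nu$ be a distribution supported on a finite set $Z\subset M$. Assume that $\langle\nu,G(\cdot,q)\rangle=0$ for all $q$ in a non-empty open subset of $M\setminus Z$. If the order of $\nu$ is at most one, then $\nu=0$. If $Z=\{x\}$ and the order is at most two, then $\langle\nu,u\rangle=c\,Pu(x)$ with a constant $c$.
\end{lemma}

{\bf Proof.} The operator with kernel $G$ maps $C_0^\infty$ into $C^\infty$. Define a distribution $v$ by $\langle v,f\rangle=\langle\nu,Gf\rangle$. Then $Pv=\nu$ by (\ref{green}), and $v$ vanishes on an open subset of the connected set $M\setminus Z$. By unique continuation, $\supp v\subset Z$. If $v\neq0$, the order of $Pv$ exceeds that of $v$ by two. Both statements follow. \qed

\medskip
Thus the functions $G(\cdot,q)$ separate points. Their 1-jets at $x$ span all 1-jets, and their 2-jets span the hyperplane $Pu(x)=0$.

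The local theorem concerns operators in a neighborhood $B$ of $0\in\mathbb C$ of the form
\begin{equation}\label{Lj}
L_j=-\dv\gamma_j\nabla,\qquad \gamma_j=\sigma_jA_j,\qquad j=1,2.
\end{equation}
Here $\sigma_j$ are smooth complex functions without zeros, $A_j$ are smooth real symmetric positive matrices with determinant one, and $A_1=I$. Green functions of $L_j$ are defined by (\ref{green}) with the Lebesgue measure. Lemma \ref{jets} holds for them with the same proof. We write $x=t+is$ and denote by $S$ the closed disk
\[
S=\{x:\ t\geq|x|^2\}.
\]

\begin{theorem}\label{tloc}
Let $G_j$ be Green functions of $L_j$ in $B$, and let $U_j:B\to\mathbb C^2$ satisfy $L_jU_j=0$. Assume that
\[
\gamma_1=\gamma_2,\quad U_1=U_2\quad\mbox{in }B\setminus S,\qquad G_1=G_2\quad\mbox{in }(B\setminus S)\times(B\setminus S).
\]
Assume also that $\Re U_1=\Re U_2$ in $B$, and that the $2\times2$ Jacobi matrices of $U_2$ and of $\Re U_2$ are invertible at the origin. Then $\gamma_1=\gamma_2$ in a neighborhood of the origin.
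\end{theorem}

The functions $U_j$ serve to exclude changes of variables. We now state the global result.

\begin{theorem}\label{tmain}
Let $G_j$ be Green functions of $P_j=-\Delta_{g_j}+V_j$ on connected surfaces $M_j$, $j=1,2$. Let $\Phi_0$ be a diffeomorphism of a non-empty connected open set $\mathcal O\subset M_1$ onto an open subset of $M_2$, such that
\[
G_1(x,y)=G_2(\Phi_0x,\Phi_0y),\qquad x,y\in\mathcal O,\quad x\neq y.
\]
Then
\begin{itemize}
\item $\Phi_0$ extends to an equivalence $\Phi$ of a connected open set $W\subset M_1$ onto an open subset of $M_2$, whose graph is closed in $M_1\times M_2$. Moreover, $G_1(x,y)=G_2(\Phi x,\Phi y)$ on $W\times W$.
\item If $(M_2,g_2)$ is complete and $|V_2|\geq c>0$ outside a compact set, then $W=M_1$. If both surfaces have these properties, then $\Phi$ is an equivalence of $M_1$ onto $M_2$.
\item In particular, if both surfaces are complete and $V_1=V_2=-\lambda$, $\lambda\in\mathbb C\setminus\{0\}$, then $\Phi_0$ extends to an isometry of $M_1$ onto $M_2$.
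\item If $V_j$ are real and $G_j$ are the minimal positive Green functions, then the sets $M_1\setminus W$ and $M_2\setminus\Phi(W)$ are polar. Completeness is not required here.
\end{itemize}
\end{theorem}

A set is called polar if it has zero logarithmic capacity in every chart.

\medskip
{\bf Remarks.} 1) The last statement is sharp, since deleting a closed polar set does not change the minimal Green function. The smaller surface can be made complete by a conformal change. Hence the condition on $|V_j|$ cannot be dropped from the second statement, and $\lambda=0$ cannot be allowed in the third (cf. \cite{ltu}).

2) Take $M_2=\mathbb R^2$. If a Green function of $-\Delta_g-\lambda$, $\lambda\neq0$, on some surface agrees with a Euclidean one on an open set, then the surface is isometric to a domain in the plane. Thus a smooth metric that is invisible in this sense at one energy arises from the flat metric by a change of variables, however it degenerates at the edge of the surface.

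\medskip
Our last theorem deals with boundary data. Let $(N,g)$ be a connected surface with smooth boundary, complete as a metric space. Neither $N$ nor $\partial N$ has to be compact. Assume that $V$ is smooth and bounded, that $|V|\geq c>0$ outside a compact set, and that $P:H^1_0(N)\to H^{-1}(N)$ is invertible. For an open arc $\Sigma\subset\partial N$, the Dirichlet-to-Neumann map is
\[
\Lambda f=\frac{\partial u}{\partial\nu}\,dl_g\Big|_\Sigma,\qquad f\in C_0^\infty(\Sigma).
\]
Here $Pu=0$, and $u$ differs from a smooth compactly supported function with boundary value $f$ by an element of $H^1_0(N)$.

\begin{theorem}\label{tdn}
Let two such triples $(N_j,g_j,V_j)$ have a common boundary arc $\Sigma$, and let $\Lambda_1=\Lambda_2$. Then there is an equivalence between the interiors of $N_1$ and $N_2$ that extends by continuity to the identity on a subarc of $\Sigma$. It is an isometry if $V_1=V_2=-\lambda\neq0$.
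\end{theorem}

This theorem is reduced to Theorem \ref{tmain} in the Appendix, part V.

\section{Proof of Theorem \ref{tloc}}

Put $b=\gamma_1-\gamma_2$, and define a complex vector field $Y$ near the origin by
\begin{equation}\label{Y}
YU_2=U_2-U_1.
\end{equation}
Both $b$ and $Y$ are smooth and vanish outside $S$. Let $w$ be a positively oriented isothermal coordinate for $A_2$, and let
\[
\psi(x)=t-t^2,\qquad Q=\{|t|<a,\ |s|<a\},\qquad h_0=a^2/100.
\]
We fix $a\in(0,1/8)$ so small that the following holds near the closure of $2Q$.

(i) All the objects above are defined, the two Jacobi matrices are invertible, and $\sigma_1+\sigma_2\neq0$. Since $\sigma_j^2=\det\gamma_j$, the differences $\sigma_1-\sigma_2$ and $A_1-A_2$ are then linear combinations of the entries of $b$ with smooth coefficients.

(ii) $\psi_{w\overline w}<0$. This is possible because $\psi_{x\overline x}=-1/2$ and $A_2-I$ vanishes to infinite order at the origin.

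(iii) There are four solutions of $L_2u=0$ whose 2-jets, together with the jet of $u=1$, span the hyperplane $L_2u(x)=0$ at each point $x$. They are provided by Lemma \ref{jets}.

One more restriction on $a$, depending only on $\gamma_1,\gamma_2$, appears in the Appendix, part I.

Let $\tau\geq\tau_0$, where $\tau_0$ is large, and let $0<h\leq h_0$. Until the last paragraph of this section we assume that
\begin{equation}\label{hyp}
\sum_{|\alpha|\leq4}|\partial^\alpha b|+|Y|\leq\tau^{-4}E\quad\mbox{in }Q,\qquad\mbox{where } E(x)=e^{\tau(\psi(x)-h)}.
\end{equation}
The constants $c,C>0$, including the exponent in $\tau^C$, do not depend on $\tau$, $h$ or the test functions, and $\tau_0$ does not depend on $h$. Note that $E$ changes by a bounded factor on each disk of radius $1/\tau$. On $Q\times Q$ we use the functions
\[
\rho=|x-y|,\qquad\Psi=\tfrac12(\psi(x)+\psi(y)),\qquad\mathcal E=e^{\tau(\Psi-h)}.
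\]

Let us pass to first order systems. For a 1-form $\omega=\omega_+dx+\omega_-d\overline x$, put
\[
D_1\omega=\big(\partial_{\overline x}\omega_++l(\omega),\ \partial_x\omega_-+l(\omega)\big),\qquad
l(\omega)=\frac{\omega_+\partial_{\overline x}\sigma_1+\omega_-\partial_x\sigma_1}{2\sigma_1}.
\]
Then $D_1du=-(4\sigma_1)^{-1}(L_1u,L_1u)$. Also, $D_1\omega=0$ in $Q$ if and only if $\omega=du$ with $L_1u=0$. The operator $D_2$ is defined by the same formula with $w,\sigma_2$ in place of $x,\sigma_1$, and it is related to $L_2$ in the same way.

A {\it double form} on $Q\times Q$ is an expression $F=\sum F_{kl}(x,y)\,dx_k\otimes dy_l$ in real coordinates. We let $D_1$ act on the first factor and the variable $x$, and $D_2$ on the second factor and the variable $y$. These actions commute. Put
\[
\mathcal DF=(D_1F,D_2F).
\]
Expand $F$ in the basis formed from $dx,d\overline x$ and $dw,d\overline w$, where $w=w(y)$. The principal part of $\mathcal D$ acts on the four components separately. It is the operator $\overline\partial$ in the complex coordinates
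\begin{equation}\label{four}
(x,w),\qquad(x,\overline w),\qquad(\overline x,w),\qquad(\overline x,\overline w),
\end{equation}
respectively. In particular, the symbol of $\mathcal D$ is injective, so interior elliptic estimates apply.

Fix $\chi\in C_0^\infty(|x|<3a/4)$ with $\chi=1$ for $|x|\leq a/2$, and let
\[
\mathcal B(F)=\int\chi^2(x)\sum_{k,l}b^{kl}(x)F_{kl}(x,x)\,dt\,ds,\qquad
\Omega=\{(x,y)\in Q\times Q:\ \Psi>2h_0\}.
\]
The equality of the Green functions is used only in the next lemma.

\begin{lemma}\label{orth}
If $\mathcal DF=0$ in $Q\times Q$, then $|\mathcal B(F)|\leq C\|F\|_{L^2(\Omega)}$.
\end{lemma}

{\bf Proof.} Let $\chi_0$ be smooth, equal to one near $S$, and supported in $\{t\geq|x|^2-h_0\}$. The coefficients of $K=[\chi_0,L_1]=[\chi_0,L_2]$ are supported outside $S$, and so $KG_1K=KG_2K$. Consider the following operators on $C_0^\infty(Q)$:
\[
T=\chi_0^2+\chi_0G_1K,\qquad T'=\chi_0^2-KG_2\chi_0.
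\]
From $L_1G_1=I$ and $G_2L_2=I$ we get
\[
L_1T=\chi_0^2L_1-K\chi_0-KG_1K,\qquad T'L_2=\chi_0^2L_2-K\chi_0-KG_2K.
\]
Hence
\begin{equation}\label{inter}
L_1-L_2=L_1T-T'L_2.
\end{equation}
The kernels of $T$ and $T'$ are supported in $\supp\chi_0\times\supp\chi_0$.

Let $J(x,y)$ be the integral of $F$ over the product of the segments $[3a/4,x]$ and $[3a/4,y]$. Since $F$ is closed in each variable, $d_xd_yJ=F$. The forms $d_xJ$ and $d_yJ$ are superpositions of forms annihilated by $D_1$ and $D_2$, respectively. Thus $L_{1,x}J=L_{2,y}J=0$. We apply the kernels of both sides of (\ref{inter}) to $\chi(x)\chi(y)J(x,y)$. The left side gives $\mathcal B(F)$ and terms containing $\nabla\chi$. On the right side only terms containing derivatives of $\chi$ remain. Therefore $\mathcal B(F)$ is the value on $J$ of a fixed distribution supported in the compact set
\[
\{(x,y):\ x,y\in\supp\chi\cap\supp\chi_0,\ \max(|x|,|y|)\geq a/2\}.
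\]
On $Q\cap\supp\chi_0$ we have $\psi\geq-2h_0$, and $\psi\geq12h_0$ if in addition $|x|\geq a/2$. So $\Psi\geq5h_0$ on this compact set. The function $\psi$ increases along the segment from a point of $\supp\chi$ to $3a/4$. Hence the values of $J$ near the compact set involve only the values of $F$ on a fixed compact subset of $\Omega$. All derivatives of $F$ there are estimated by $\|F\|_{L^2(\Omega)}$. \qed

\medskip
Next we construct the horn. Define $p(\rho)$ for $\rho>0$ by
\begin{equation}\label{p}
p'(\rho)=\Big[\frac12\ln\Big(1+\frac{\tau^2\rho^2}8\Big)\Big]^{-1/2},\qquad p(1/\tau)=0.
\end{equation}
If $\rho\leq1/\tau$, then $4/(\tau\rho)\leq p'\leq4/(\tau\rho)+C\tau\rho$. Consequently,
\begin{equation}\label{pest}
c(\tau\rho)^4\leq e^{\tau p(\rho)}\leq(\tau\rho)^4,\qquad\rho\leq1/\tau.
\end{equation}
We put $p(0)=-\infty$ and
\[
\Theta=p(\rho)-\Psi+h,\qquad H=\{(x,y)\in Q\times Q:\ \Theta\leq0\}=\{e^{\tau p(\rho)}\leq\mathcal E\}.
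\]
For $\rho\geq1/\tau$ the derivative $p'$ is uniformly bounded, and it tends to zero pointwise as $\tau\to\infty$. Hence $p(1)\leq h_0$ for large $\tau$, and
\begin{equation}\label{far}
\Omega\subset H,\qquad\mathcal E\geq1\quad\mbox{on }\Omega.
\end{equation}
The following two lemmas are proved in the Appendix, parts I and II. The second is derived from the first.

\begin{lemma}\label{horn}
There is a function $\vartheta\geq0$ of class $C^2(\overline Q\times\overline Q)$ that is plurisubharmonic in each of the coordinate systems (\ref{four}) and whose zero set in $Q\times Q$ is $H$.
\end{lemma}

\begin{lemma}\label{solve}
Let $F_1$ be a smooth double form on $\overline Q\times\overline Q$, and let $f=\mathcal DF_1$. Then there is a smooth double form $F_2$ on $Q\times Q$ such that
\[
\mathcal DF_2=f,\qquad\int_H|F_2|^2\mathcal E^{3/2}\leq C\int_H|f|^2\mathcal E^{3/2}+1.
\]
\end{lemma}

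We also need two Carleman estimates (see the Appendix, part III). For $1\leq\beta\leq5/4$ and $v\in C_0^\infty(2Q)$,
\begin{equation}\label{carl}
\|E^{-\beta}v\|_{L^2}\leq\|E^{-\beta}\partial_{\overline w}v\|_{L^2},\qquad
\|E^{-\beta}v\|_{L^2}\leq\|E^{-\beta}L_1v\|_{L^2}.
\end{equation}

By a {\it test pair} $(x_0,\eta)$ we mean a point $x_0\in S\cap Q$ with $E(x_0)<1$ and a function $\eta\in C_0^\infty(|x-x_0|<1/\tau)$. For such a pair $|x_0|^2\leq2h_0$, so $\chi=1$ on $\supp\eta$. The next lemma contains the gain in the exponent.

\begin{lemma}\label{key}
Let $u$ be a fixed solution of $L_2u=0$ near the closure of $2Q$. Then for each test pair
\[
\Big|\int\eta\,L_1(u-Yu)\Big|\leq\tau^CE(x_0)^{5/4}\|\eta\|_{C^2}.
\]
\end{lemma}

{\bf Proof.} We may assume that $\|\eta\|_{C^2}=E(x_0)^{-5/4}$. Let $U_{j,1},U_{j,2}$ be the components of $U_j$, and define smooth functions $c_1,c_2$ by $du=\sum c_i\,dU_{2,i}$. By (\ref{Y}),
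\begin{equation}\label{Yu}
Yu=\sum_i c_i(U_{2,i}-U_{1,i}).
\end{equation}
By duality, the second estimate in (\ref{carl}) gives solutions of $L_1k_i=c_iL_1\eta$ in $2Q$ with $\|E^{5/4}k_i\|_{L^2}\leq C$. Interior estimates in disks of radius $1/\tau$ show that
\begin{equation}\label{k}
|k_i|+|\nabla k_i|\leq\tau^CE^{-5/4}\quad\mbox{in }\overline Q.
\end{equation}
Consider the double form
\[
F_0=d\eta(x)\otimes du(y)-\sum_idk_i(x)\otimes dU_{2,i}(y).
\]
We have $D_2F_0=0$ and
\[
D_1F_0=(D_1d\eta)(x)\otimes\Big[du(y)-\sum_ic_i(x)\,dU_{2,i}(y)\Big].
\]
The bracket vanishes when $y=x$. Let $F_1=\chi_1(\tau\rho)F_0$, where $\chi_1$ is smooth, equals one on $[0,1/2]$ and vanishes on $[1,\infty)$. The derivatives of the cut-off are supported where $\tau\rho\geq1/2$. Therefore $f=\mathcal DF_1$ satisfies
\begin{equation}\label{f}
|f|\leq\tau^C\rho\,E(x)^{-5/4},\qquad f=0\quad\mbox{for }\rho\geq1/\tau.
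\end{equation}
On $H\cap\supp f$ the weights $\mathcal E$ and $E(x)$ are comparable, and $\rho\leq CE(x)^{1/4}$ by (\ref{pest}). The integral of $\rho^2$ in $y$ over a disk of this radius is $O(E(x))$. Hence
\[
\int_H|f|^2\mathcal E^{3/2}\leq\tau^C\int_QE^{-5/2}\,E^{3/2}\,E\leq\tau^C.
\]
Lemma \ref{solve} provides $F_2$ with $\mathcal DF_2=f$ and
\begin{equation}\label{F2}
\int_H|F_2|^2\mathcal E^{3/2}\leq\tau^C.
\end{equation}

Let us estimate $F_2$ on the diagonal. Put $m=\min(1,E)$ and $r(x)=c\tau^{-1}m(x)^{1/4}$. If $c$ is small and $x\in\supp\chi$, then (\ref{pest}) shows that the ball $B_x\subset\mathbb R^4$ with center $(x,x)$ and radius $r(x)$ lies in $H$. The interior estimate for $\mathcal D$, rescaled to this ball, reads
\[
|F_2(x,x)|^2\leq Cr^{-4}\int_{B_x}|F_2|^2+Cr^2\sup_{B_x}|f|^2.
\]
We multiply it by $m^2$ and integrate over $\supp\chi$. By (\ref{f}), the last term contributes at most $\tau^C\int m^3E^{-5/2}\leq\tau^C$. In the first term we change the order of integration. The centers $x$ for which $B_x$ contains a given point have comparable values of $m$ and fill a set of area $O(r^2)$. Since $m^2r^{-2}\leq C\tau^2E^{3/2}$, we obtain from (\ref{F2}) that
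\[
\int_{\supp\chi}m^2|F_2(x,x)|^2\leq\tau^C.
\]
As $|b|\leq Cm$, this gives $|\mathcal B(F_2)|\leq\tau^C$.

Further, $\mathcal D(F_1-F_2)=0$, and $\|F_1-F_2\|_{L^2(\Omega)}\leq\tau^C$ by (\ref{far}), (\ref{k}) and (\ref{F2}). Lemma \ref{orth} yields $|\mathcal B(F_1-F_2)|\leq\tau^C$. Thus
\[
|\mathcal B(F_0)|=|\mathcal B(F_1)|\leq\tau^C.
\]

It remains to evaluate $\mathcal B(F_0)$ by integration by parts. The terms containing derivatives of $\chi$ are integrals over $S\cap\{a/2\leq|x|\leq3a/4\}$. There $E\geq1$, so these terms are $O(\tau^C)$ by (\ref{k}). Since $(L_1-L_2)u=L_1u$ and $(L_1-L_2)U_2=L_1(U_2-U_1)$, we get
\begin{align*}
\mathcal B(F_0)&=\int\eta L_1u-\sum_i\int\chi^2k_i\,L_1(U_{2,i}-U_{1,i})+O(\tau^C)\\
&=\int\eta L_1u-\sum_i\int c_i(U_{2,i}-U_{1,i})L_1\eta+O(\tau^C).
\end{align*}
In view of (\ref{Yu}), this proves the lemma. \qed

\medskip
Weak estimates are turned into pointwise ones by the following lemma, proved in the Appendix, part IV.

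\begin{lemma}\label{interp}
Let $v$ be a fixed smooth function on $\overline Q$ that vanishes outside $S$. Assume that $|\int v\eta|\leq\tau^CE(x_0)^\beta\|\eta\|_{C^2}$ for all test pairs. Then for each $\alpha$ and each $\beta'\in(0,\beta)$ there is $C'$ such that $|\partial^\alpha v|\leq\tau^{C'}E^{\beta'}$ in $Q$.
\end{lemma}

\begin{lemma}\label{step}
There is $C_0$ such that (\ref{hyp}) implies
\[
\sum_{|\alpha|\leq4}|\partial^\alpha b|+|Y|\leq\tau^{C_0}E^{9/8}\quad\mbox{in }Q.
\]
\end{lemma}

{\bf Proof.} We call a fixed smooth function $v$ {\it small} if for each $\alpha$ and each $\beta\in(1,5/4)$ there is $C$ such that (\ref{hyp}) implies $|\partial^\alpha v|\leq\tau^CE^\beta$ in $Q$. We will show that $b$ and $Y$ are small.

By (\ref{hyp}) and Lemma \ref{interp}, every derivative of $b$ and $Y$ is bounded by $\tau^CE^{3/4}$. Hence all expressions that are quadratic in $b$, $Y$ and their derivatives are small. By Lemmas \ref{key} and \ref{interp}, $L_1(u-Yu)$ is small for each of the four solutions in (iii). Now
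\[
L_1(u-Yu)=Ru-(L_1-L_2)Yu,\qquad R:=L_1-L_2-[L_2,Y].
\]
So $Ru$ is small. The operator $R$ has order two and annihilates constants. By (iii),
\begin{equation}\label{R}
R=\mu L_2+R',
\end{equation}
where the coefficients of $R'$ are small, and $\mu$ is a smooth function vanishing outside $S$.

In the coordinate $w$, let $Y=Y^+\partial_w+Y^-\partial_{\overline w}$. Since $A_1,A_2$ are real, the principal parts of $L_2$ and $L_1$ have the form
\[
-\sigma_2n_2\,\partial_w\partial_{\overline w},\qquad
-\sigma_1n_2(\kappa\,\partial_w^2+\overline\kappa\,\partial_{\overline w}^2)-\sigma_1n_1\partial_w\partial_{\overline w},
\]
where $n_1,n_2>0$ and $\kappa$ is linear in $A_1-A_2$. The coefficients of $\partial_w^2$ and $\partial_{\overline w}^2$ in (\ref{R}) show that
\[
\sigma_1\kappa-\sigma_2\partial_{\overline w}Y^+\qquad\mbox{and}\qquad\sigma_1\overline\kappa-\sigma_2\partial_wY^-
\]
are small. Here $\sigma_1$ may be replaced by $\sigma_2$, since the error is quadratic in $b$. Hence $\partial_{\overline w}Z$ is small, where $Z=Y^+-\overline{Y^-}$. We apply the first estimate in (\ref{carl}) to $\chi Z$. As $E\geq1$ on $S\cap\supp\nabla\chi$, we get $\|E^{-\beta}\chi Z\|_{L^2}\leq\tau^C$ for each $\beta\in(1,5/4)$. By Lemma \ref{interp}, $Z$ is small. So is $\Im Y$, because $Y-\overline Y=Z\partial_w-\overline Z\partial_{\overline w}$. The real part of (\ref{Y}) is
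\[
(\Re Y)(\Re U_2)=(\Im Y)(\Im U_2).
\]
The Jacobi matrix of $\Re U_2$ is invertible, and therefore $Y$ is small.

Now (\ref{R}) says that $L_1-L_2-\mu L_2$ has small coefficients. That is, $b-\mu\gamma_2$ and $\dv b-\mu\dv\gamma_2$ are small. Taking the divergence of the first expression and subtracting the second, we see that $\gamma_2\nabla\mu$ is small. Since $\mu=0$ for $t\leq0$ and $E$ increases in $t$, integration in $t$ shows that $\mu$ is small. Hence $b$ is small. \qed

\medskip
We can now finish the proof of Theorem \ref{tloc}. By Lemma \ref{step}, if (\ref{hyp}) holds for $(\tau,h)$, then it holds for
\[
\tau'=\frac98\tau,\qquad h'=h-(C_0+4)\frac{\ln\tau'}{\tau'}.
\]
When this step is repeated indefinitely, the total decrease of $h$ is at most $C_1\tau^{-1}\ln\tau$, where $\tau$ is the initial value and $C_1$ depends only on $C_0$. We start with $h=2C_1\tau^{-1}\ln\tau$. The right side of (\ref{hyp}) then equals $\tau^{-4-2C_1}e^{\tau\psi}$. Since $b$ and $Y$ vanish for $t\leq0$, the left side is at most $C_k\max(\psi,0)^k\leq C'_k\tau^{-k}e^{\tau\psi}$ for every $k$. Thus (\ref{hyp}) holds and $h\leq h_0$ if the initial $\tau$ is large enough. The iteration gives (\ref{hyp}) with $\tau_n\to\infty$ and $h_n\geq h/2$. Hence $b=0$ on $\{x\in Q:\psi<h/2\}$, which is a neighborhood of the origin. \qed

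\section{Proof of Theorem \ref{tmain}}

Let $\Gamma$ be the set of pairs $(x_1,x_2)\in M_1\times M_2$ such that
\begin{equation}\label{match}
G_1(x_1,q)=G_2(x_2,\Phi_0q)\quad\mbox{for all }q\in\mathcal O\mbox{ with }q\neq x_1,\ \Phi_0q\neq x_2.
\end{equation}
This set is closed and contains the graph of $\Phi_0$. By Lemma \ref{jets}, each of the points $x_1,x_2$ determines the other. Consider all diffeomorphisms of connected open sets containing $\mathcal O$ onto open subsets of $M_2$ whose graphs lie in $\Gamma$. Their union is again such a diffeomorphism. We denote it by $\Phi$, and its domain by $W$.

\begin{lemma}\label{eqv}
The map $\Phi$ is an equivalence, and $G_1(x,y)=G_2(\Phi x,\Phi y)$ on $W\times W$.
\end{lemma}

{\bf Proof.} By (\ref{match}), the pull-back $\Phi^*P_2$ annihilates the functions $G_1(\cdot,q)$, $q\in\mathcal O$, away from their poles. Lemma \ref{jets} gives $\Phi^*P_2=cP_1$ with a function $c$. Comparing the principal symbols and the terms of order zero, we get $c>0$, $\Phi^*g_2=g_1/c$ and $V_2\circ\Phi=cV_1$. So $\Phi$ is an equivalence, and $G_2(\Phi x,\Phi y)$ is a Green function of $P_1$ in $W$. Its difference with $G_1$ is annihilated by $P_{1,x}+P_{1,y}$ and vanishes on $\mathcal O\times\mathcal O$. By unique continuation, it vanishes on $W\times W$. \qed

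\medskip
Let us show that the graph of $\Phi$ is closed. Let $(p_1,p_2)$ belong to its closure, and hence to $\Gamma$. By Lemma \ref{jets}, there are finitely many points $q_m\in\mathcal O$, with $q_m\neq p_1$ and $\Phi_0q_m\neq p_2$, such that the 1-jets of $G_1(\cdot,q_m)$ at $p_1$ span all 1-jets, and so do the 1-jets of $G_2(\cdot,\Phi_0q_m)$ at $p_2$. Put
\[
u_{1,i}=\sum_mc_{im}G_1(\cdot,q_m),\qquad u_{2,i}=\sum_mc_{im}G_2(\cdot,\Phi_0q_m),\qquad i=0,1,2,
\]
and $U_j=(u_{j,1},u_{j,2})/u_{j,0}$. We choose $c_{im}\in\mathbb C$ so that, for both $j$, we have $u_{j,0}(p_j)\neq0$ and the Jacobi matrices of $U_j$ and $\Re U_j$ are invertible at $p_j$. This is possible since each of these conditions fails only on a proper real algebraic set of coefficients.

By (\ref{match}), $U_1(p_1)=U_2(p_2)$. Hence there are neighborhoods $B_j$ of $p_j$ that contain no poles, in which the conditions above hold at every point, and such that
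\[
\iota=(\Re U_2)^{-1}\circ\Re U_1:\ B_1\to B_2
\]
is a diffeomorphism. We may take $B_1$ to be a disk in an isothermal chart. The set
\[
W'=\{x\in W\cap B_1:\ \Phi x\in B_2\}
\]
is open and non-empty, and $\Phi=\iota$ on $W'$ by (\ref{match}). It is enough to prove that $W'=B_1$, for then $p_1\in W$ and $\Phi p_1=p_2$.

Assume the contrary. Then $W'$ contains an open disk whose boundary passes through a point $x_*\in B_1\setminus W'$. After a M\"obius change of the chart, $x_*=0$ and this disk is the exterior of $S$. We use the new coordinate near $x_*$, and transfer it to $B_2$ by $\iota$. In this coordinate
\[
\sqrt{\det g_j}\,u_{j,0}\,P_j(u_{j,0}v)=L_jv,\qquad\sigma_j=u_{j,0}^2,\quad A_j=\sqrt{\det g_j}\,g_j^{-1},
\]
with $L_j$ as in (\ref{Lj}). The function $G_j(x,y)/(u_{j,0}(x)u_{j,0}(y))$ is a Green function of $L_j$, and $L_jU_j=0$. Lemma \ref{eqv} and the definition of $\iota$ show that all the assumptions of Theorem \ref{tloc} hold. Thus $\gamma_1=\gamma_2$ in a disk $B'$ centered at the origin.

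It follows that $u_{1,0}^2=u_{2,0}^2$ in $B'$. These functions have no zeros, and $u_{1,0}=u_{2,0}$ outside $S$, so $u_{1,0}=u_{2,0}$ in $B'$. For each $q\in\mathcal O$, the function $[G_1(x,q)-G_2(\iota x,\Phi_0q)]/u_{1,0}(x)$ is therefore annihilated by $L_1$ in $B'$ with at most two points removed. It vanishes outside $S$, and hence identically. So the graph of $\iota|_{B'}$ lies in $\Gamma$. By the maximality of $W$, we get $B'\subset W'$, which contradicts $x_*\notin W'$. This proves the first statement.

We turn to the second statement. If $W\neq M_1$, there is a smooth path $\ell:[0,1]\to M_1$ with $\ell([0,1))\subset W$ and $\ell(1)\notin W$. Since the graph of $\Phi$ is closed, $\Phi(\ell(t))$ has no limit points as $t\to1$. So the path $\Phi\circ\ell$ eventually leaves every compact set, and its length is infinite by completeness. Hence the integral of $|V_2|^{1/2}$ along it is infinite. By (\ref{equiv}), this integral equals the integral of $|V_1|^{1/2}$ along $\ell$, which is finite. Thus $W=M_1$. The same argument for $\Phi^{-1}$ completes the proof of the second statement. The third is a particular case of it.

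It remains to prove the last statement. Assume that $W\neq M_1$ and fix $q\in W$. Let $\Omega_{j,n}$ be an exhaustion of $M_j$ by smooth relatively compact domains, with $\Omega_{j,n}=M_j$ if $M_j$ is compact. Their Dirichlet Green functions $G_{j,n}$ increase to $G_j$. Since the graph of $\Phi$ is closed, the set
\[
W_n=\{x\in W\cap\Omega_{1,n}:\ \Phi x\in\Omega_{2,n}\}
\]
is relatively compact in $W$. For large $n$, consider on its closure the function
\[
v_n(x)=G_{1,n}(x,q)+G_{2,n}(\Phi x,\Phi q)-G_1(x,q).
\]
By Lemma \ref{eqv}, $P_1v_n=\delta_q$ in $W_n$, and each of the first two terms is at most $G_1(x,q)$. At each point of $\partial W_n$ one of these two terms vanishes, so $v_n\leq0$ there. The maximum principle gives $v_n\leq G_W(\cdot,q)$, where $G_W\leq G_1$ is the minimal Green function of $W$. Letting $n\to\infty$, we obtain $G_W(\cdot,q)=G_1(\cdot,q)$ in $W$.

The left side tends to zero at each regular boundary point of $W$ in $M_1$, while $G_1>0$. So all points of $\partial W$ are irregular. By Kellogg's theorem the irregular points form a polar set, and a closed polar set does not disconnect a domain (see \cite{ransford}). Hence $M_1\setminus W=\partial W$ is polar. The set $M_2\setminus\Phi(W)$ is treated in the same way. \qed

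\section{Appendix}

{\bf I. Proof of Lemma \ref{horn}.} In this part the constants do not depend on $a$ either. Let $v=\tau^2\rho^2/8$. Differentiation of (\ref{p}) gives $-p''=p'^3v/(2\rho(1+v))$. Since $v/(1+v)\leq\ln(1+v)$, we have for $\rho\leq1$
\begin{equation}\label{pp}
0\leq-p''\leq\frac{p'}\rho,\qquad-p''\leq\frac{p'^3}{2\rho},\qquad p'\leq C\Big(1+\frac1{\tau\rho}\Big)\leq\frac C\rho.
\end{equation}
In particular, $|\nabla\Theta|\leq C\rho^{-1}$ and $|\nabla^2\Theta|\leq C\rho^{-2}$.

We first compute the Levi form $X\overline X\Theta$ for the two flat structures, which correspond to $w=y$. For the coordinates $(x,y)$ we take $X=\xi\partial_x+\zeta\partial_y$, and for $(x,\overline y)$ we take $X=\xi\partial_x+\zeta\partial_{\overline y}$, with constant $\xi,\zeta$ and $|\xi|^2+|\zeta|^2=1$. In both cases $-X\overline X\Psi=1/4$. We claim that
\begin{equation}\label{levi}
X\overline X\Theta\geq\frac14-\frac{p'}\rho|X\Theta|^2.
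\end{equation}
In the first case $X\overline Xp=\frac14(p''+p'/\rho)|\xi-\zeta|^2\geq0$, and the claim follows. In the second case put $e=(x-y)/\rho$ and $\xi_\pm=\overline e\xi\pm e\zeta$. Then $X\rho=\xi_-/2$ and $X\overline X\rho=|\xi_+|^2/(4\rho)$. By (\ref{pp}),
\begin{equation}\label{levi2}
X\overline Xp=\frac14\Big(p''|\xi_-|^2+\frac{p'}\rho|\xi_+|^2\Big)\geq\frac{p'}{4\rho}\Big(|\xi_+|^2-\frac12p'^2|\xi_-|^2\Big).
\end{equation}
With $\psi_1=1-2\Re x$ and $\psi_2=1-2\Re y$, we have
\[
8X\Theta=(4p'-\psi_1e+\psi_2\overline e)\,\xi_--(\psi_1e+\psi_2\overline e)\,\xi_+.
\]
The real part of the first coefficient is $4p'+2(\Re(x-y))^2/\rho\geq4p'$. The modulus of the second coefficient is less than $4$. Hence $p'|\xi_-|\leq|\xi_+|+2|X\Theta|$, and so $\frac12p'^2|\xi_-|^2\leq|\xi_+|^2+4|X\Theta|^2$. Together with (\ref{levi2}), this proves (\ref{levi}).

Next we show that on the set $\Pi=\{(x,y)\in\overline Q\times\overline Q:\Theta\geq0\}$
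\begin{equation}\label{bsmall}
|b(y)|+|\nabla b(y)|\leq C\rho^4.
\end{equation}
One of the points $x,y$, call it $y'$, satisfies $\psi(y')\leq\Psi\leq h+p(\rho)$. If $\rho\leq1/\tau$, then $\tau^{-4}E(y')\leq\rho^4$ by (\ref{pest}). If $\rho>1/\tau$, then $p(\rho)\leq C\rho$. As $\partial_t\psi\geq1/2$ and $h>0$, we can then move $y'$ to the left by at most $C\rho$, staying in $\overline Q$, until $\psi(y')\leq h$. Again $\tau^{-4}E(y')\leq\rho^4$. In both cases (\ref{hyp}) shows that the derivatives of $b$ of order at most four are bounded by $\rho^4$ at a point within distance $C\rho$ of $y$. Taylor's formula gives (\ref{bsmall}).

Now consider the coordinates $(x,w)$ and $(x,\overline w)$. The field $\partial_w$ is proportional to $\partial_y+\nu\partial_{\overline y}$ with $|\nu|\leq C|b|$, and $\partial_w\partial_{\overline w}$ is proportional to $\dv A_2\nabla$. Let $X'$ be obtained from $X$ by replacing $\partial_y$ with $\partial_y+\nu\partial_{\overline y}$, or $\partial_{\overline y}$ with the conjugate field. By (\ref{bsmall}), on $\Pi$ we have $X'\Theta=X\Theta+O(\rho^3)$, and the Levi form of $\Theta$ on $X'$ equals $X\overline X\Theta+O(\rho^2)$. If $X'\Theta=0$, then (\ref{levi}) shows that this Levi form is at least $1/4-C\rho^2$. Since $\rho\leq3a$, it is at least $1/8$ when $a$ is small enough. This is the last restriction on $a$.

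The set $\Pi$ is compact and does not meet the diagonal. By compactness, there is $n_0$ such that the Levi form of $\Theta$ plus $n_0|X'\Theta|^2$ is positive on $\Pi$ for all $X'$ and both structures. In other words, $e^{n_0\Theta}$ has a positive Levi form on $\Pi$. The size of $n_0$ is immaterial. The function
\[
\vartheta=\big[\max(e^{n_0\Theta}-1,0)\big]^3
\]
has the required properties in the first two coordinate systems (\ref{four}). The other two are their conjugates and have the same plurisubharmonic functions. \qed

\medskip
{\bf II. Proof of Lemma \ref{solve}.} We use the following theorem of H\"ormander \cite[Th.~2.2.1$'$]{horm}. {\it Let the Levi form of a function $\varphi\in C^2$ on a pseudoconvex domain in $\mathbb C^2$ be bounded below by a constant $\varkappa>0$. Then every $\overline\partial$-closed form $\omega\in L^2(e^{-\varphi})$ of type $(0,1)$ or $(0,2)$ equals $\overline\partial v$ with $\varkappa\|v\|^2\leq\|\omega\|^2$.} The norms here and below are those of $L^2(e^{-\varphi})$.

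For $(0,1)$-forms $\omega$ in the domains of both $\overline\partial$ and its Hilbert space adjoint, this implies
\begin{equation}\label{basic}
\varkappa\|\omega\|^2\leq\|\overline\partial^*\omega\|^2+\|\overline\partial\omega\|^2.
\end{equation}
Indeed, let $\omega'=\overline\partial v$ be the projection of $\omega$ on the closed forms. Then $\|\omega'\|^2=(\overline\partial^*\omega,v)$, whence $\varkappa\|\omega'\|^2\leq\|\overline\partial^*\omega\|^2$. The form $\omega''=\omega-\omega'$ is the solution of $\overline\partial\omega''=\overline\partial\omega$ of least norm, whence $\varkappa\|\omega''\|^2\leq\|\overline\partial\omega\|^2$.

In each of the coordinate systems (\ref{four}), the domain $Q\times Q$ is a product of planar domains and is therefore pseudoconvex. We take
\[
\varphi=-\tfrac32\tau(\Psi-h)+n\vartheta,\qquad e^{-\varphi}=\mathcal E^{3/2}e^{-n\vartheta},\qquad n>0.
\]
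By (ii) and Lemma \ref{horn}, estimate (\ref{basic}) holds in all four systems with $\varkappa=c\tau$, for every $n$.

Put $\mathcal D'(f_1,f_2)=D_1f_2-D_2f_1$. Then $\mathcal D'\mathcal D=0$. We give both operators their maximal domains. They differ from the direct sums of four $\overline\partial$-operators by multiplications by bounded matrices. These multiplications do not change the domains of the operators or of their adjoints, and their norms do not depend on $\varphi$. Hence for $\tau\geq\tau_0$ and all $n$,
\[
\|\omega\|^2\leq\|\mathcal D^*\omega\|^2+\|\mathcal D'\omega\|^2.
\]
Let $\omega$ be in the domain of $\mathcal D^*$, and let $\omega'$ be its projection on $\ker\mathcal D'$. Then $\omega-\omega'$ is orthogonal to the range of $\mathcal D$, so $\mathcal D^*\omega'=\mathcal D^*\omega$. As $\mathcal D'f=0$,
\[
|(f,\omega)|=|(f,\omega')|\leq\|f\|\,\|\mathcal D^*\omega\|.
\]
By the Hahn--Banach theorem, $f=\mathcal DF_2$ with $\|F_2\|\leq\|f\|$. The form $F_2$ is smooth by ellipticity. Finally, $e^{-\varphi}=\mathcal E^{3/2}$ on $H$, and the integral of $|f|^2e^{-\varphi}$ over the complement of $H$ tends to zero as $n\to\infty$. It remains to take $n$ large. \qed

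\medskip
{\bf III. Proof of (\ref{carl}).} For a real $\varphi$ and a compactly supported $v$, integration by parts in the coordinate $w$ gives
\[
\int|\partial_{\overline w}v|^2e^\varphi=\int|\partial_wv+\varphi_wv|^2e^\varphi+\int\varphi_{w\overline w}|v|^2e^\varphi.
\]
If $e^\varphi=E^{-2\beta}$, then $\varphi_{w\overline w}\geq c\tau$ by (ii), and the first estimate follows for large $\tau$. In the coordinate $x$ we have $\varphi_{x\overline x}=\beta\tau$. The same identity and its conjugate give $\|E^{-\beta}\Delta v\|_{L^2}\geq4\beta\tau\|E^{-\beta}v\|_{L^2}$. This implies the second estimate, because $L_1=\sqrt{\sigma_1}(-\Delta+V_0)\sqrt{\sigma_1}$ with a bounded $V_0$. \qed

\medskip
{\bf IV. Proof of Lemma \ref{interp}.} The estimate is trivial outside $S$ and where $E\geq1$. Let $x_0\in S\cap Q$ and $\varepsilon=E(x_0)<1$. Choose $\theta>0$ and an integer $k$ such that $\theta(4+|\alpha|)\leq\beta-\beta'$ and $\theta k\geq\beta'$. Let $\eta_0\in C_0^\infty(|x|<1)$ have integral one and vanishing moments of orders $1,\dots,k-1$. Put $r=\varepsilon^\theta/\tau$ and $\eta_r(x)=r^{-2}\eta_0((x-x_0)/r)$. Then $(x_0,\partial^\alpha\eta_r)$ is a test pair, and by Taylor's formula
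\[
|\partial^\alpha v(x_0)|\leq Cr^k+\Big|\int v\,\partial^\alpha\eta_r\Big|\leq Cr^k+C\tau^C\varepsilon^\beta r^{-4-|\alpha|}\leq\tau^{C'}\varepsilon^{\beta'}.
\]
\qed

\medskip
{\bf V. Proof of Theorem \ref{tdn}.} Let $s$ be a coordinate near a point of $\Sigma$. On each $N_j$ it extends to coordinates $(s,t)$, $t\geq0$, such that $s+it$ is holomorphic up to $O(t^\infty)$. To get them, take isothermal coordinates in a half-disk and an almost analytic extension of the change of the boundary parameter. A conformal change of $(g_j,V_j)$ supported near the point affects neither the assumptions nor $\Lambda_j$. So we may assume that $g_j=ds^2+dt^2+O(t^\infty)$ near the point.

As in \cite{leeu}, $\Lambda_j$ is locally a pseudodifferential operator. Its symbol is the value at $t=0$ of the formal solution $\Lambda(t)=|D_s|+\dots$ of the equation
\[
\Lambda(t)^2-\partial_t\Lambda(t)=D_s^2+V_j.
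\]
The term of order $-k-1$ in the symbol equals $(2|\xi|)^{-k-1}\partial_t^kV_j$ plus an expression in the functions $\partial_t^lV_j$, $l<k$, and their derivatives in $s$. Hence $V_1$ and $V_2$ have the same Taylor series at $t=0$. We extend both metrics to $t<0$ by $ds^2+dt^2$, and both potentials by the same smooth function.

Let $\eta(s)\geq0$ be a smooth function that is positive exactly on a short interval. Attach the set $\mathcal O=\{-\varepsilon\eta(s)<t<0\}$ and its boundary to $N_j$, and denote the resulting surface by $\widetilde N_j$. It is mapped onto $N_j$ by a diffeomorphism that equals the identity outside a compact set and tends to the identity in $C^1$ as $\varepsilon\to0$. Thus $P_j:H_0^1(\widetilde N_j)\to H^{-1}(\widetilde N_j)$ is invertible for small $\varepsilon$. Let $G_j$ be the kernel of the inverse.

If $f\in C_0^\infty(\mathcal O)$, then the trace of $G_1f$ on $\partial N_1$ belongs to $C_0^\infty(\Sigma)$. Solve the Dirichlet problem in $N_2$ with this trace, and extend the solution to $\mathcal O$ by $G_1f$. Since $\Lambda_1=\Lambda_2$, the result satisfies $P_2u=f$ in $\widetilde N_2$. It belongs to $H_0^1$, so it equals $G_2f$. Hence $G_1=G_2$ on $\mathcal O\times\mathcal O$.

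We apply the first statement of Theorem \ref{tmain} to the interiors of $\widetilde N_j$. If $W$ is not the whole interior of $\widetilde N_1$, take a path $\ell$ as in Section 4. As before, $\Phi(\ell(t))$ has no limit points in the interior of $\widetilde N_2$ as $t\to1$, and it cannot leave every compact subset of $\widetilde N_2$. So it has a limit point on $\partial\widetilde N_2$. The functions $G_2(\cdot,q)$ vanish there. Hence $G_1(\ell(1),q)=0$ for all $q\in\mathcal O$, which contradicts Lemma \ref{jets}. The same argument applies to $\Phi^{-1}$. Thus $\Phi$ is an equivalence between the interiors of $\widetilde N_1$ and $\widetilde N_2$. It is the identity on $\mathcal O$, and its restriction to the complement of $\overline{\mathcal O}$ is the required map. \qed

\end{document}
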